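\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newtheorem{Coro}{Corollary}[section]
\newtheorem{Rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Rot}{\mathsf{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\1}{\langle}
\newcommand{\2}{\rangle}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\diag}{\mathop{\rm diag}}

\begin{document}

\title{On the integrability of the forced Benjamin-Ono equation on $\T$}
\author{Claude}
\date{Autonomous unpublished manuscript}
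\maketitle

\begin{abstract}
We prove that the forced Benjamin-Ono equation $\partial_tu=\partial_x(|D|u-u^2+V)$ on $\T$ is completely integrable whenever $V$ is a trigonometric polynomial of degree at most two, of any size. It has a Lax pair with a spectral parameter, and the spectral invariants Poisson commute. For any $s\ge0$, all orbits are relatively compact in $H^s(\T,\R)$, and the solutions issued from an open and dense set of initial data are almost periodic and move linearly on invariant tori. If $V$ contains a higher harmonic, then the energy is the only member of the Benjamin-Ono hierarchy that can be continued to first order in the forcing.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
The subject of this paper is the forced Benjamin-Ono equation on $\T=\R/2\pi\Z$,
\begin{equation}\label{eq:fBO}
\partial_tu=\partial_x\big(|D|u-u^2+V\big),\qquad D=-i\partial_x ,
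\end{equation}
where $u(t,x)$ is real and $V(x)$ is a given smooth real function. It models the nearly resonant flow of a deep stratified fluid over a topography \cite{Ma,FP}. The mean $c=\widehat u(0)$ is conserved and measures the detuning from resonance. The equation has the Hamiltonian form $\partial_tu=\partial_x\nabla H_V$, with
\[
H_V(u)=\frac1{2\pi}\int_0^{2\pi}\Big(\frac12u|D|u-\frac13u^3+Vu\Big)dx .
\]
For $V=0$, G\'erard and Kappeler \cite{GK} constructed global Birkhoff coordinates and deduced that all solutions are almost periodic. With a view to perturbation theory, G\'erard, Kappeler, and Topalov \cite{GKT2} then showed that the Birkhoff map is a real analytic diffeomorphism.

A nonconstant $V$ destroys the conservation of the $L^2$-norm, and $H_V$ is unbounded above and below. The classical conservation laws therefore give no bound that is uniform in time. We show that for
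\begin{equation}\label{eq:V}
V(x)=V_1e^{ix}+V_2e^{2ix}+\overline{V_1}e^{-ix}+\overline{V_2}e^{-2ix},\qquad V_1,V_2\in\C,
\end{equation}
equation \eqref{eq:fBO} is nevertheless an integrable system. No smallness is assumed.

Write $H^s_r=H^s(\T,\R)$. We call a compact invariant set a {\em Kronecker torus} if it is homeomorphic to a finite or countable product of circles, and has a structure of compact abelian group for which the flow is the translation by a continuous one-parameter subgroup.

\begin{Th}\label{th:main}
Let $V$ be given by \eqref{eq:V} and let $s\ge0$.
\begin{itemize}
\item[(i)] Smooth solutions of \eqref{eq:fBO} are global, and their flow extends to a continuous flow $\Sc^t$ on $H^s_r$. Every orbit is relatively compact in $H^s_r$. In particular, $\sup_{t\in\R}\|\Sc^tu_0\|_{H^s}<\infty$ for all $u_0\in H^s_r$.
\item[(ii)] There is an open, dense, invariant set $\mathcal O^s\subset H^s_r$, every point of which lies on a Kronecker torus. For $u_0\in\mathcal O^s$, the curve $t\mapsto\Sc^tu_0\in H^s_r$ is almost periodic.
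\item[(iii)] For any $M>0$ there is $c_M>0$ so that $\mathcal O^s$ contains every $u_0\in H^s_r$ whose mean $c$ satisfies $c<-c_M$ and $\|u_0-c\|_{L^2}<M$.
\end{itemize}
\end{Th}

The proof starts from a Lax pair. Let $H_+$ be the Hardy space and $T_a$ the Toeplitz operator on $H_+$ with symbol $a$. Set
\[
L_u:=D-T_u+\tfrac12,\qquad B_u:=i\big(D^2-DT_u-T_uD+T_{|D|u}\big),\qquad \widetilde B_u:=B_u+iL_u .
\]
Up to the constant $1/2$, $(L_u,B_u)$ is the usual Lax pair of the unforced equation.

\begin{Th}\label{th:Lax}
Let $\alpha,\beta$ be complex trigonometric polynomials of degree at most one such that $\alpha\beta+V$ is constant. Then smooth solutions of \eqref{eq:fBO} satisfy $\partial_t\LL_u=[\mathcal B_u,\LL_u]$, where
\begin{equation}\label{eq:Laxpair}
\LL_u=\begin{pmatrix}L_u&T_\alpha\\ T_\beta&-L_u\end{pmatrix},\qquad
\mathcal B_u=\begin{pmatrix}\widetilde B_u&T_{\alpha'}\\ -T_{\beta'}&\widetilde B_u\end{pmatrix}.
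\end{equation}
Any $V$ as in \eqref{eq:V} admits a rational family $(\alpha_\lambda,\beta_\lambda)$ of such pairs, given by \eqref{eq:family}. The local spectral invariants \eqref{eq:invariant} of the corresponding operators $\LL_u(\lambda)$ all Poisson commute.
\end{Th}

The restriction on the degree is not an artifact of the method. Let $\ell_0<\ell_1<\cdots$ be the eigenvalues of $L_u$, and let $f:\R\to\R$ be real analytic, with $f''$ of at most polynomial growth. For $s$ large,
\[
\mathcal F_f(u):=\sum_{n\ge0}\big(f(\ell_n(u))-f(n+\tfrac12)\big)
\]
is a $C^1$ first integral of the unforced equation on the space $H^s_{r,0}$ of functions of mean zero. Polynomials $f$ give the Benjamin-Ono hierarchy, and $f(x)=-x^2$ gives $H_0$.

\begin{Th}\label{th:converse}
Let $V\in C^\infty(\T,\R)$ with $\widehat V(k)\neq0$ for some $k\ge3$. Assume that there is a $C^1$ function $\mathcal G$ on $H^s_{r,0}$ such that, at every smooth $u$, the derivative of $\mathcal F_f+\varepsilon\mathcal G$ along $\partial_x\nabla H_{\varepsilon V}$ is $O(\varepsilon^2)$. Then $f(x)=ax^2+b$, so that $\mathcal F_f$ is a multiple of $H_0$.
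\end{Th}

\begin{Rem}
In general $\mathcal O^s\ne H^s_r$. Let $w=\cos x-\frac{25}{12}$ and $V=\frac12\cos2x-\frac{31}6\cos x$, so that $|D|w-w^2+V$ is constant. A comparison of Fourier coefficients shows that $u=w+(1-|p|^2)|1-pe^{ix}|^{-2}$, with $|p|<1$, solves \eqref{eq:fBO} if
\[
i\dot p=\Big(\frac{1+|p|^2}{1-|p|^2}-\frac{25}6\Big)p+1+p^2 .
\]
The point $p=1/2$ is a saddle, with exponents $\pm\sqrt{5/12}$. Its stable manifold gives nonstationary solutions that converge as $t\to+\infty$, and these are not almost periodic. So for this $V$ there are no global Birkhoff coordinates, and the flow is not conjugate to the unforced one.
\end{Rem}

\begin{Rem}
Theorem \ref{th:converse} is an obstruction in the sense of Poincar\'e. It does not exclude first integrals of a different type, and it does not assert that unbounded orbits exist.
\end{Rem}

\begin{Rem}
The substitution $u(t,x)=\tilde u(t,x-vt)+v/2$ extends Theorem \ref{th:main} to a moving forcing $V(x-vt)$, in the moving frame. Some restriction on the time dependence is needed: by \cite{Z}, random forces taking values in a two dimensional space can produce unbounded trajectories.
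\end{Rem}

\noindent
{\em Ideas of the proof of Theorem \ref{th:main}.}
The spectrum of $\LL_u$ is close to $\{\pm\ell_n\}$, so it does not detect the signs of the $\ell_n$. For this reason we do not look for a coercive conservation law. We use two real forms of the Lax operator instead. One is self-adjoint for an indefinite metric and has a conserved Morse index, which bounds the number of very negative eigenvalues of $L_u$. The other is self-adjoint. Once that number is bounded, its spectral gaps are barriers that $\ell_0$ cannot cross.

We then express $\LL_u(\lambda)$ in the Birkhoff coordinates of the unforced equation. It extends analytically to complex neighborhoods of balls in the unweighted space $\ell^2$. On that space the Poisson structure is bounded, so Cauchy's estimate controls Hamiltonian vector fields. The averages of the large eigenvalues over a circle in the $\lambda$-plane turn out to generate $2\pi$-periodic flows. They define an action of an infinite dimensional torus, which we linearize by averaging. What remains is an integrable system with finitely many degrees of freedom. No small divisors occur.

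\smallskip
\noindent
{\em Outline of the proofs.}
Theorem \ref{th:Lax} is proved in Sections \ref{sec:Lax} and \ref{sec:Poisson}. Section \ref{sec:extension} contains the analytic extension and the spectral asymptotics, Section \ref{sec:compact} the a priori bounds, and Section \ref{sec:coordinates} the torus action. Theorems \ref{th:main} and \ref{th:converse} are proved in Section \ref{sec:proofs}. The periodicity of the flows (Proposition \ref{prop:periodic}) is postponed to Section \ref{sec:periodic}.

\smallskip
\noindent
{\em Related work.}
The closest earlier results are finite dimensional. Inozemtsev \cite{I} found integrable extensions of Calogero-Sutherland systems by external fields. Polychronakos \cite{P} obtained the Sutherland system in the potentials \eqref{eq:V} from a unitary matrix model. Our Lax pair was suggested by that model, with the unitary matrix replaced by the shift on $H_+$. Block Lax matrices for the related Calogero-Painlev\'e systems appear in \cite{BCR}. Hydrodynamic limits and soliton solutions of particle systems in external fields are studied in \cite{AGK,KP}. We are not aware of an earlier Lax pair for \eqref{eq:fBO}, or of uniform bounds for its general solutions.

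For perturbations of the Benjamin-Ono equation on $\T$, invariant tori have been constructed by KAM methods \cite{LY,MZ,H}, and stability over long finite times is proved in \cite{BeG,BG}. These works allow other, in part much more general, perturbations. They require the perturbation or the solution to be small.

Several classical ideas enter the proofs. These are the $r$-matrix and factorization method \cite{RS} with a reduction group \cite{Mi}, the definition of actions by contour integrals \cite{FM}, Bochner's linearization of compact group actions, and the Liouville-Arnold argument. For averaging over infinite tori in a related setting, see \cite{KuP}.

\smallskip
\noindent
{\em Notation.}
We write $\1f|g\2=\frac1{2\pi}\int_0^{2\pi}f\bar g\,dx$ and $\1f,g\2=\1f|\bar g\2$. Gradients refer to $\1\cdot,\cdot\2$. The Hamiltonian vector field of $F$ is $X_F=\partial_x\nabla F$, and $\{F,G\}=dG[X_F]$. We set $H^s_+=H^s\cap H_+$, and $S=T_{e^{ix}}$ is the shift. Thus $S^*S={\rm Id}$ and $SS^*={\rm Id}-\1\cdot|1\21$. The Pauli matrices are $\sigma_1,\sigma_2,\sigma_3$. By $\h^\sigma$ we denote the real Hilbert space of complex sequences $(\zeta_n)_{n\ge1}$ with $\sum n^{2\sigma}|\zeta_n|^2<\infty$, and $\|\zeta\|$ always means the norm of $\h^0$. Except in the proof of Theorem \ref{th:converse}, $V$ is given by \eqref{eq:V}, and we fix $\rho\in(0,1]$ with $\rho|V_2|\le1/2$.

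\section{Preliminaries}\label{sec:prelim}
We collect the results on the unforced equation that will be used. They are stated in the references for $c=0$. Adding a constant to $u$ shifts $L_u$ and leaves its eigenfunctions unchanged.

\begin{Prop}[{\cite[Sections 2--4]{GK}}]\label{prop:GK}
Let $u\in H^0_r$ have mean $c$. Then $L_u$ is self-adjoint with domain $H^1_+$, has compact resolvent, and satisfies
\begin{equation}\label{eq:shift}
S^*L_uS=L_u+1 .
\end{equation}
Its eigenvalues are
\begin{equation}\label{eq:ell}
\ell_n=n+\tfrac12-c-\tau_n,\qquad\tau_n:=\sum_{k>n}\gamma_k,\qquad\gamma_k\ge0,
\end{equation}
and
\begin{equation}\label{eq:generating}
\1(L_u-\nu)^{-1}1|1\2=\frac1{\ell_0-\nu}\prod_{p\ge1}\Big(1-\frac{\gamma_p}{\ell_p-\nu}\Big).
\end{equation}
The orthonormal eigenfunctions $f_n$, normalized by $\11|f_0\2>0$ and $\1Sf_n|f_{n+1}\2>0$, depend continuously on $u$. For smooth $u$,
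\begin{equation}\label{eq:oldLax}
[B_u,L_u]=-T_{\partial_x(|D|u-u^2)} .
\end{equation}
\end{Prop}

For $n\ge1$ put
\[
K_n(\nu):=\frac1{\nu-\ell_0}\prod_{1\le p\ne n}\Big(1-\frac{\gamma_p}{\ell_p-\nu}\Big),\qquad \kappa_n:=K_n(\ell_n),\qquad\kappa_n^*:=K_n(\ell_n-\gamma_n),
\]
and let $\kappa_0:=\prod_{p\ge1}\big(1-\gamma_p/(\ell_p-\ell_0)\big)$. The Birkhoff coordinates $\zeta_n$ are defined by $\11|f_n\2=\sqrt{\kappa_n}\,\zeta_n$. By \eqref{eq:generating}, $|\zeta_n|^2=\gamma_n$ for $n\ge1$, and $\zeta_0=1$.

\begin{Prop}[{\cite{GK,GKT1}, \cite[Theorem 1.1]{GKT2}}]\label{prop:GKT}
For $s\ge0$, the map $u\mapsto(c,\zeta)$, $\zeta=(\zeta_n)_{n\ge1}$, is a real analytic diffeomorphism $H^s_r\to\R\times\h^{s+1/2}$. One has $\|u-c\|^2_{L^2}=2\sum n\gamma_n$, $\nabla\zeta_n\in H^1$, and
\[
\{\zeta_n,\zeta_k\}=0,\qquad\{\zeta_n,\bar\zeta_k\}=-i\delta_{nk}.
\]
The unforced equation reads $\dot\zeta_n=i\omega_n\zeta_n$, where
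\begin{equation}\label{eq:omega}
\omega_n=n^2-2cn-2\sum_{k\ge1}\min(n,k)\gamma_k=2(\ell_0+\dots+\ell_{n-1}).
\end{equation}
\end{Prop}

We freely identify $u$ with $(c,\zeta)$. If $\nabla F\in H^1$, then $d\zeta_n[X_F]=-dF[X_{\zeta_n}]$, so that $X_F$ is given in these coordinates by
\begin{equation}\label{eq:canonical}
\dot c=0,\qquad\dot\zeta_n=i\,\partial F/\partial\bar\zeta_n .
\end{equation}

\section{The Lax pair}\label{sec:Lax}
In this section we derive the Lax equation and introduce the spectral parameter.

\begin{Lem}\label{lem:algebra}
Let $u$ be smooth and let $\alpha,\beta$ have degree at most one. Then
\[
[\widetilde B_u,T_\alpha]=L_uT_{\alpha'}+T_{\alpha'}L_u,\qquad T_{\alpha'}T_\beta+T_\alpha T_{\beta'}=T_{(\alpha\beta)'} .
\]
\end{Lem}
\begin{proof}
In the Fourier basis, $(B_u)_{jk}=i\big(j^2\delta_{jk}-2\min(j,k)\widehat u(j-k)\big)$. The row $j=0$ vanishes, and for $j\ge1$,
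\[
(B_u)_{j,k+1}-(B_u)_{j-1,k}=i\big((2j-1)\delta_{j-1,k}-2\widehat u(j-1-k)\big)=2i(L_u)_{j-1,k}.
\]
Hence $[B_u,S]=2iSL_u$. (An equivalent identity underlies the explicit formula of \cite{G}.) Therefore $[\widetilde B_u,S]=i(SL_u+L_uS)$. Taking adjoints gives $[\widetilde B_u,S^*]=-i(S^*L_u+L_uS^*)$, and the first identity follows.

The operator $T_\alpha T_\beta-T_{\alpha\beta}$ is a multiple of $\1\cdot|1\21$, so it commutes with $D$. Since $i[D,T_a]=T_{a'}$, this is the second identity.
\end{proof}

\begin{proof}[Proof of the Lax equation in Theorem \ref{th:Lax}]
By the first identity of Lemma \ref{lem:algebra}, the off-diagonal blocks of $[\mathcal B_u,\LL_u]$ vanish. By the second, the diagonal blocks are $\pm\big([B_u,L_u]+T_{(\alpha\beta)'}\big)$. As $(\alpha\beta)'=-V'$, \eqref{eq:oldLax} gives
\[
[\mathcal B_u,\LL_u]=-T_{\partial_x(|D|u-u^2+V)}\,\sigma_3=\partial_t\LL_u .\qedhere
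\]
\end{proof}

\begin{Rem}
If $V_2=0$, Lemma \ref{lem:algebra} also shows that $L_u^2-T_V$ is a Lax operator. It corresponds to the Hamiltonian matrix of \cite{P}.
\end{Rem}

For $\lambda\in\C$ with $\lambda\ne0$ and $\lambda^2|V_2|^2\ne1$, define
\begin{equation}\label{eq:family}
\begin{aligned}
\alpha_\lambda&:=e^{-ix}-\lambda\,\frac{V_1+\lambda V_2\overline{V_1}}{1-\lambda^2|V_2|^2}-\lambda V_2e^{ix},\\
\beta_\lambda&:=\lambda^{-1}e^{ix}-\frac{\overline{V_1}+\lambda\overline{V_2}V_1}{1-\lambda^2|V_2|^2}-\overline{V_2}e^{-ix}.
\end{aligned}
\end{equation}
Multiplying out shows that $E(\lambda):=\alpha_\lambda\beta_\lambda+V$ is independent of $x$. Let $\LL_u(\lambda)$ be the corresponding operator \eqref{eq:Laxpair}. It is a bounded perturbation of $L_u\sigma_3$ and has compact resolvent.

Conjugation by a constant diagonal matrix replaces $(\alpha,\beta)$ by $(\mu\alpha,\mu^{-1}\beta)$. Since $\overline{\alpha_\lambda}=\bar\lambda\,\beta_{\bar\lambda}$, the adjoint of $\LL_u(\lambda)$ is conjugate to $\LL_u(\bar\lambda)$. Moreover, $\LL_u(\pm\rho)$ is conjugate to
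\begin{equation}\label{eq:realforms}
\LL^\pm_u:=\begin{pmatrix}L_u&T_{a_\pm}\\ \pm T_{\overline{a_\pm}}&-L_u\end{pmatrix},\qquad a_\pm:=\rho^{-1/2}\alpha_{\pm\rho}.
\end{equation}
Both $\LL_u^+$ and $\sigma_3\LL_u^-$ are self-adjoint.

Let $Q_u$ be the Riesz projector of $\LL_u(\lambda)$ for a fixed closed contour, and let $j\ge1$. We call
\begin{equation}\label{eq:invariant}
F(u)=\tr\big(\LL_u(\lambda)^jQ_u\big)
\end{equation}
a {\em local spectral invariant}. It is defined and analytic on the open set where the contour avoids the spectrum. Its differential is $dF[v]=-\tr(P\,T_v\sigma_3)$, where $P=j\LL_u(\lambda)^{j-1}Q_u$ has finite rank and commutes with $\LL_u(\lambda)$. Writing $P_{11},P_{22}$ for the diagonal blocks of $P$, we get
\begin{equation}\label{eq:gradient}
\nabla F=-\sum_i\phi_i\overline{\psi_i},\qquad\text{where}\quad A:=P_{11}-P_{22}=\sum_i\1\cdot|\psi_i\2\phi_i .
\end{equation}
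The resolvents of $\LL_u(\lambda)$ and of its adjoint are analytic functions of $u\in H^s_r$, with values in the bounded operators $(H^s_+)^2\to(H^{s+1}_+)^2$. Hence $X_F$ is analytic from $H^s_r$ to $H^s$ for every $s\ge0$.

Since $\tr(P[\mathcal B_u,\LL_u])=0$, the Lax equation gives
\begin{equation}\label{eq:conserved}
\{H_V,F\}=0
\end{equation}
for smooth $u$, and by density for $u\in H^2_r$.

A continuous path in $H^0_r$ is called {\em isospectral} if the mean, and the spectrum of $\LL_u(\lambda)$ for each $|\lambda|=\rho$, are constant along it. Power sums determine a finite set of eigenvalues. So a path is isospectral if it has constant mean and all local spectral invariants are locally constant along it.

\section{Poisson relations}\label{sec:Poisson}
The goal of this section is to put the vector fields $X_F$ in Lax form. We first assume that $V_2\ne0$. After a translation in $x$, which conjugates $\LL_u(\lambda)$, we have $V_2=-r^2$ with $r>0$. Put $\lambda=z^2/r^2$ and $\mu=r/z$. Then $\LL_u(\lambda)$ is conjugate to
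\[
\A_u(z)=L_u\sigma_3+\frac rz\begin{pmatrix}0&S^*\\S&0\end{pmatrix}+rz\begin{pmatrix}0&S\\S^*&0\end{pmatrix}+\begin{pmatrix}0&p(z)\\p(1/z)&0\end{pmatrix},
\]
where $p(z)=-\frac zr\,(V_1-z^2\overline{V_1})/(1-z^4)$. This conjugation does not change the operator $A$ in \eqref{eq:gradient}. One has
\begin{equation}\label{eq:symA}
\A_u(-z)=\sigma_3\A_u(z)\sigma_3,\qquad\A_u(1/z)=-\sigma_2\A_u(z)\sigma_2 .
\end{equation}
The last term of $\A_u$ vanishes at $0$ and $\infty$. Its poles are simple. The residues at $\pm1$ are multiples of $\sigma_2$, and those at $\pm i$ are multiples of $\sigma_1$.

Let $u$ be smooth and let $F$ be a local spectral invariant of $\A_u(w)$, where $w\neq0$ and $w^4\ne1$. Take $P,A,\phi_i,\psi_i$ as in \eqref{eq:gradient}. With $k(z):=(w+z)/(w-z)$, define
\begin{equation}\label{eq:M}
\begin{aligned}
M(z)&:=k(z)P+k(-z)\sigma_3P\sigma_3+k(1/z)\sigma_2P\sigma_2+k(-1/z)\sigma_1P\sigma_1,\\
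\Theta&:=4\sum_iT_{\phi_i}T_{\overline{\psi_i}}-2A ,
\end{aligned}
\end{equation}
where $\Theta$ acts on each of the two components. Then
\begin{equation}\label{eq:symM}
M(-z)=\sigma_3M(z)\sigma_3,\qquad M(1/z)=\sigma_2M(z)\sigma_2,\qquad M(0)=2A\sigma_3 .
\end{equation}

\begin{Lem}\label{lem:rmatrix}
The derivative of $\A_u(z)$ in the direction $X_F$ is $\frac1{4i}[\Theta+M(z),\A_u(z)]$.
\end{Lem}
\begin{proof}
Write $L=L_u$ and consider the rational function $\mathcal C(z)=[M(z),\A_u(z)]$, which has the symmetries \eqref{eq:symA}. It has no pole at $\pm w^{\pm1}$, because $P$ commutes with $\A_u(w)$. It has no pole at $\pm1$ or $\pm i$, because by \eqref{eq:symM}, $M(\pm1)$ commutes with $\sigma_2$ and $M(\pm i)$ commutes with $\sigma_1$. Only simple poles at $0$ and $\infty$ remain. Expanding at $0$ and using the symmetries, we get
\[
\mathcal C(z)=Y_0\sigma_3+\frac rz\begin{pmatrix}0&U'\\U&0\end{pmatrix}+rz\begin{pmatrix}0&U\\U'&0\end{pmatrix},
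\]
with $U=-2(AS+SA)$ and $U'=2(AS^*+S^*A)$.

The matrix $M'(0)$ is off-diagonal. Let $m_+$ and $m_-$ be its upper and lower entries. The two diagonal entries of the constant term of $\mathcal C$ are
\[
Y_0=2[A,L]+r(m_+S-S^*m_-),\qquad-Y_0=2[A,L]+r(m_-S^*-Sm_+).
\]
Multiply the second identity by $S^*$ on the left and $S$ on the right, and add the first. This gives
\begin{equation}\label{eq:Y0}
Y_0-S^*Y_0S=2[A,L]+2S^*[A,L]S .
\end{equation}

For smooth $\phi,\psi\in H_+$ one has $[T_\phi T_{\bar\psi},S]=\1S\cdot|\psi\2\phi$ and $[T_\phi T_{\bar\psi},S^*]=-\1\cdot|\psi\2S^*\phi$. Hence $[\Theta,S]=-U$ and $[\Theta,S^*]=-U'$, so that
\[
[\Theta+M(z),\A_u(z)]=Y\sigma_3,\qquad Y:=[\Theta,L]+Y_0 .
\]
Taking the commutator of \eqref{eq:shift} with $\Theta$, we obtain
\[
S^*[\Theta,L]S-[\Theta,L]=U'LS+S^*LU=2[A,L]+2S^*[A,L]S .
\]
Together with \eqref{eq:Y0}, this shows that $S^*YS=Y$.

Let $h=\sum\phi_i\overline{\psi_i}$. For continuous $a,b$, the operator $T_aT_b-T_{ab}$ is compact. Therefore $Y-4iT_{h'}$ is compact. It is also invariant under $X\mapsto S^*XS$, and $S^n\to0$ weakly, so it vanishes. Since $X_F=-h'$, the derivative of $\A_u(z)$ along $X_F$ is $T_{h'}\sigma_3=Y\sigma_3/(4i)$.
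\end{proof}

\begin{Prop}\label{prop:involution}
Let $F,G$ be local spectral invariants, for equal or different values of $\lambda$. Then $\{F,G\}=0$ wherever both are defined in $H^0_r$.
\end{Prop}
\begin{proof}
Assume that $V_2\ne0$, that $u$ is smooth, and that $G$ belongs to a value $z\ne\pm w^{\pm1}$. By Lemma \ref{lem:rmatrix}, $dG[X_F]=\frac1{4i}\tr\big(P_G[\Theta+M(z),\A_u(z)]\big)$. This is zero because $P_G$ commutes with $\A_u(z)$. The bracket is continuous in $u$, in $V$, and in the two spectral parameters, so the general case follows.
\end{proof}

This completes the proof of Theorem \ref{th:Lax}.

\section{Analytic extension of the Lax operator}\label{sec:extension}
We now write $\LL_u(\lambda)$ in the basis $(f_n)$ and extend it to complex values of the coordinates. The complexification of $\h^0$ consists of pairs $(\zeta,\eta)$, with squared norm $\frac12(\|\zeta\|^2+\|\eta\|^2)$. The real points are those with $\eta=\bar\zeta$. We set $\zeta_0=\eta_0=1$ and $\gamma_n=\zeta_n\eta_n$ for $n\ge1$, and define $\ell_n$ by \eqref{eq:ell}.

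For $R\ge1$, let $\mathbb B_R$ be the open ball of radius $R$ in $\h^0$. For $c_0\in\R$ and $\delta>0$, put
\[
\D_\delta:=\big\{(c,\zeta,\eta):\ \re c<c_0,\ |\im c|<\delta,\ {\rm dist}\big((\zeta,\eta),\mathbb B_R\big)<\delta\big\}.
\]
This set is convex. We fix $\delta\le1/100$, depending only on $R$, so small that on $\D_\delta$ the sequence $(\gamma_n)$ is within $1/100$ in $\ell^1$ of a nonnegative sequence with sum less than $R^2$. Unless stated otherwise, constants depend only on $R$, $\rho$, and a bound for $V$.

\begin{Lem}\label{lem:Z}
The matrix $Z_{pn}=\1Sf_n|f_p\2$, $p,n\ge0$, extends holomorphically to $\D_\delta$, and
\begin{equation}\label{eq:Zbound}
|Z_{pn}-\delta_{p,n+1}|\le C|\zeta_p||\eta_{n+1}| .
\end{equation}
\end{Lem}
\begin{proof}
Assume first that $u$ is real and that all $\gamma_n$ are positive. By \eqref{eq:shift}, $S^*$ annihilates $(L_u-\ell_n-1)Sf_n$. Hence $Sf_n=C_n(L_u-\ell_n-1)^{-1}1$ for some $C_n\in\C$. The derivative of \eqref{eq:generating} at $\nu=\ell_n+1$ is $\kappa^*_{n+1}/\gamma_{n+1}$. The conditions $\|Sf_n\|=1$ and $Z_{n+1,n}>0$ then give $C_n=\bar\zeta_{n+1}/\sqrt{\kappa_{n+1}^*}$. Therefore
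\begin{equation}\label{eq:Z}
Z_{n+1,n}=\sqrt{\frac{\kappa_{n+1}}{\kappa^*_{n+1}}},\qquad
Z_{pn}=\sqrt{\frac{\kappa_p}{\kappa^*_{n+1}}}\ \frac{\zeta_p\,\eta_{n+1}}{\ell_p-\ell_n-1}\quad(p\ne n+1).
\end{equation}
By continuity, this holds for all $u\in H^0_r$. (Equivalent formulas appear in \cite{GK}.)

We use \eqref{eq:Z} as the definition on $\D_\delta$. Let $\nu$ lie on the segment from $\ell_n-\gamma_n$ to $\ell_n$, and let $p\ne n$. The $p$th factor of $K_n(\nu)$ is $(\ell_{p-1}+1-\nu)/(\ell_p-\nu)$. Up to a common sign, its numerator and denominator lie within $1/50$ of the interval $[\,|p-n|,|p-n|+R^2\,]$. So its principal logarithm is $O(|\gamma_p|)$, and so is the derivative of that logarithm in $\nu$. Also, $\nu-\ell_0$ lies within $1/50$ of $[n,n+R^2]$. The product $\kappa_0$ is treated in the same way.

It follows that $\kappa_0$, $n\kappa_n$, and $n\kappa_n^*$ have bounded holomorphic logarithms, and that $\log(\kappa_n/\kappa_n^*)=O(|\gamma_n|)$. This gives \eqref{eq:Zbound} for $p=n+1$. For $p\ne n+1$, use in addition
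\[
|\ell_p-\ell_n-1|\ge\tfrac12|p-n-1|,\qquad n+1\le2\max(p,1)\,|p-n-1| .\qedhere
\]
\end{proof}

The matrix of $S^*$ is obtained by transposing $Z$ and exchanging $\zeta$ and $\eta$. Thus $\LL_u(\lambda)$ is represented on $\ell^2\oplus\ell^2$ by
\[
\LL=\begin{pmatrix}\Lambda&\mathbf a\\ \mathbf b&-\Lambda\end{pmatrix},\qquad\Lambda=\diag(\ell_n)_{n\ge0},
\]
and this operator is holomorphic on $\D_\delta\times\{\rho/2<|\lambda|<3\rho/2\}$. By \eqref{eq:Zbound}, $\mathbf a=\mathbf a^0+\mathbf a^1$ and $\mathbf b=\mathbf b^0+\mathbf b^1$. Here $\mathbf a^0,\mathbf b^0$ are the tridiagonal Toeplitz matrices of $\alpha_\lambda,\beta_\lambda$, and $\mathbf a^1,\mathbf b^1$ are uniformly bounded in the Hilbert-Schmidt norm. We denote the standard basis of $\ell^2$ by $(e_n)$ and set $n_c:=n-\re c$.

\begin{Lem}\label{lem:spectrum}
There is $t_*\ge1$, depending only on $R$, $\rho$, a bound for $V$, and $\max(c_0,0)$, with the following property. If $N\ge0$ and $N-c_0\ge t_*$, then on $\D_\delta\times\{\rho/2<|\lambda|<3\rho/2\}$:
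\begin{itemize}
\item[(i)] If $n\ge N$, $\re\nu\ge\re\ell_n-1$, and $|\nu-\ell_m|\ge1/3$ for all $m$, then $\pm\nu$ are in the resolvent set of $\LL$. At these points the resolvents of $\LL$ and of $\Lambda\sigma_3$ differ by $O(1/n_c)$.
\item[(ii)] For $n\ge N$, each of the discs $|\nu\mp\ell_n|<1/3$ contains exactly one eigenvalue, which is simple. The strip $|\re\nu|<\re\ell_N-1/2$ contains exactly $2N$ eigenvalues, counted with multiplicity.
\item[(iii)] The eigenvalue $\nu_n(\lambda)$ near $\ell_n$, $n\ge N$, is holomorphic and satisfies
\[
\nu_n=\ell_n+\frac{E(\lambda)}{2(n-c)}+O\Big(\frac1{n_c^2}+\frac{x_n}{n_c}\Big),\qquad\text{where } x_n\ge0,\ \ \sum_nx_n^2\le C .
\]
\end{itemize}
\end{Lem}
\begin{proof}
If $t_*$ is large and $\re\nu\ge\re\ell_n-1$, then $\re(\nu+\ell_m)\ge n_c/2$ for all $m$. Hence $(\Lambda+\nu)^{-1}$ and
\[
W(\nu):=\mathbf a(\Lambda+\nu)^{-1}\mathbf b
\]
are $O(1/n_c)$. Eliminating the second component reduces the inversion of $\LL-\nu$ to that of $\Lambda-\nu+W(\nu)$. A Neumann series gives (i) for $\nu$, and $-\nu$ is treated symmetrically. The same bounds hold for $(\theta\mathbf a,\theta\mathbf b)$, $0\le\theta\le1$, and the spectrum stays in a fixed horizontal strip. So the Riesz projectors have the same ranks as for $\theta=0$, which proves (ii).

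By (i), the eigenvector for $\nu_n$ has first component $f=e_n+O(1/n_c)$. We normalize its $n$th entry to be $1$. The $n$th entry of the equation $(\Lambda-\nu_n+W(\nu_n))f=0$ gives
\[
\nu_n-\ell_n=\sum_m\frac{\mathbf a_{nm}\mathbf b_{mn}}{\nu_n+\ell_m}+O(n_c^{-2}).
\]
Let $x_n$ be the sum of $\delta_{n0}$ and the $\ell^2$-norms of the $n$th row of $\mathbf a^1$ and the $n$th column of $\mathbf b^1$. Replacing $\mathbf a,\mathbf b$ by $\mathbf a^0,\mathbf b^0$ costs $O(x_n/n_c)$. In the remaining terms $|m-n|\le1$, so $\nu_n+\ell_m=2(n-c)+O(1)$. Finally, $\sum_m\mathbf a^0_{nm}\mathbf b^0_{mn}=E(\lambda)$ for $n\ge1$. This proves (iii).
\end{proof}

Our candidates for action variables are
\begin{equation}\label{eq:actions}
J_n:=\frac1{2\pi i}\oint_{|\lambda|=\rho}\nu_n(\lambda)\frac{d\lambda}\lambda\quad(n\ge N),\qquad\Gamma_n:=J_n-J_{n-1}-1\quad(n>N).
\end{equation}
They are holomorphic on $\D_\delta$. They are real at real points, because there $\nu_n(\bar\lambda)=\overline{\nu_n(\lambda)}$. By Lemma \ref{lem:spectrum}(iii) and the Cauchy-Schwarz inequality,
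\begin{equation}\label{eq:close}
|J_n-\ell_n|\le\frac C{n_c},\qquad\sum_{k>n}|\Gamma_k-\gamma_k|\le\frac C{\sqrt{n_c}}\qquad\text{on }\D_\delta,\quad n\ge N .
\end{equation}
To control Sobolev norms, we need a finer estimate at real points.

\begin{Lem}\label{lem:fine}
Fix a real $c<c_0$ and an integer $K\ge1$, and let $g_n:=\sum_{|m-n|\le2K+1}\gamma_m$. There are $C$ and $n_1$, depending also on $c$ and $K$, so that for $\zeta\in\mathbb B_R$ and $n\ge n_1$,
\[
\big|J_n(c,\zeta)-J_n(c,0)+\tau_n\big|\le C\big(g_n+n^{-2}\tau_n+n^{-K}\big).
\]
\end{Lem}
\begin{proof}
We prove the estimate for $\nu_n(\lambda)$, uniformly in $|\lambda|=\rho$. Let $\LL^0$ and $\nu^0_n$ correspond to $\zeta=0$. Let $\phi$ and $\psi$ be the eigenvectors of $\LL^0$ and of its transpose for $\nu_n^0$, normalized as in the previous proof. Both equal $(e_n,0)+O(1/n)$.

The first component of $\phi$ solves $f=e_n-G_nWf$, where $G_n$ is the bounded diagonal matrix that inverts $\Lambda-\nu_n^0$ on $e_n^\perp$ and vanishes on $e_n$. For $\zeta=0$, the matrix $W=O(1/n)$ has only five nonzero diagonals. Iterating $K$ times, we see that up to $O(n^{-K})$, both components of $\phi$ are supported in the window $|m-n|\le2K$. The same holds for $\psi$.

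Put $\Delta:=\LL-\LL^0+\tau_n$, which is a bounded operator. Its diagonal blocks are $\diag_m(\tau_n-\tau_m)$ and $\diag_m(\tau_n+\tau_m)$, and its off-diagonal blocks are $\mathbf a^1$ and $\mathbf b^1$. In the window, $|\tau_n-\tau_m|\le g_n$. By \eqref{eq:Zbound}, the rows and columns of $\mathbf a^1,\mathbf b^1$ with index in the window have norm $O(\sqrt{g_n})$, and the entries with both indices in the window are $O(g_n)$. Since the second components of $\phi,\psi$ are $O(1/n)$,
\begin{equation}\label{eq:Delta}
\|\Delta\phi\|^2+\|\Delta^\top\psi\|^2+|\psi\cdot\Delta\phi|\le C\big(g_n+n^{-2}\tau_n+n^{-K}\big).
\end{equation}

With $d:=\nu_n-\nu_n^0+\tau_n$, we have
\[
(\LL-\nu_n)\phi=(\Delta-d)\phi,\qquad(\LL^\top-\nu_n)\psi=(\Delta^\top-d)\psi .
\]
Let $Q$ be the Riesz projector of $\LL$ for $\nu_n$. By Lemma \ref{lem:spectrum}, $Q$ and the reduced resolvent at $\nu_n$ are uniformly bounded, and $Q\phi=\phi+O(1/n)$. Applying $Q$ to the first identity gives $|d|\le C\|\Delta\phi\|$. Applying the reduced resolvent then gives $\|\phi-Q\phi\|\le C\|\Delta\phi\|$. Hence
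\[
\psi\cdot(\Delta-d)\phi=\big((\Delta^\top-d)\psi\big)\cdot(\phi-Q\phi)=O\big(\|\Delta\phi\|^2+\|\Delta^\top\psi\|^2\big).
\]
As $\psi\cdot\phi=1+O(1/n)$, the claim follows from \eqref{eq:Delta}.
\end{proof}

\section{Compactness of isospectral components}\label{sec:compact}
We first show that the $\Gamma_n$ control all Sobolev norms inside a ball of $\h^0$. We then show that isospectral paths stay in such a ball.

\begin{Prop}\label{prop:compact}
Let $s\ge0$, $c<c_0$, and $\zeta^*\in\mathbb B_R\cap\h^{s+1/2}$. Then
\[
\big\{\zeta\in\mathbb B_R:\ \Gamma_n(c,\zeta)=\Gamma_n(c,\zeta^*)\ \ \forall n>N\big\}
\]
is a relatively compact subset of $\h^{s+1/2}$.
\end{Prop}
\begin{proof}
By \eqref{eq:close}, $d_n:=J_n(c,\zeta)-J_n(c,0)$ tends to $0$. Its increments are determined by the $\Gamma_n$, so $(d_n)$ is the same for all $\zeta$ in the set. Take $K>2s+2$. For large $n$, Lemma \ref{lem:fine} gives
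\begin{equation}\label{eq:twosided}
|d_n|\le2\tau_n+C(g_n+n^{-K}),\qquad\tau_n\le2|d_n|+C(g_n+n^{-K}).
\end{equation}
For $\sigma>-1$, the sums $\sum_{n\ge1}n^\sigma\tau_n$ and $\sum_{n\ge2}n^{\sigma+1}\gamma_n$ are comparable. The first inequality, applied to $\zeta^*$, thus gives $\sum n^{2s}|d_n|<\infty$.

By the second inequality, if $-1<\sigma\le2s$ and $\sum n^\sigma\gamma_n$ is bounded on the set, then so is $\sum n^{\sigma+1}\gamma_n$. Starting from $\sigma=2s-\lceil2s\rceil$, we conclude that $\sum n^{2s+1}\gamma_n$ is bounded. Using \eqref{eq:twosided} once more, we get for large $m$
\[
\sum_{n>2m}n^{2s+1}\gamma_n\le C\sum_{n\ge m}n^{2s}\tau_n\le C\sum_{n\ge m}n^{2s}|d_n|+\frac Cm .
\]
So the tails are uniformly small.
\end{proof}

\begin{Prop}\label{prop:barrier}
For any $R_0\ge1$ there is $R_1\ge R_0$ with the following property. An isospectral path $u(t)$ that starts at a point with $|c|\le R_0$ and $\|\zeta\|\le R_0$ satisfies $\|\zeta(u(t))\|\le R_1$ for all $t$.
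\end{Prop}
\begin{proof}
In this proof, constants depend only on $R_0$, $\rho$, and $V$.

{\em Step 1: few eigenvalues of $L_u$ are very negative.} Choose $\nu\in[0,1]$ outside the spectrum of $\LL^-_{u(0)}$ (cf. \eqref{eq:realforms}). The operator $\sigma_3(\LL^-_{u(t)}-\nu)$ is self-adjoint and differs from $\diag(L_{u(t)},L_{u(t)})$ by an operator of norm at most $b:=1+\|a_-\|_{L^\infty}$. Its eigenvalues, listed in increasing order, are continuous in $t$. By isospectrality they never vanish. So the number of negative ones is constant, and the min-max principle gives
\[
\#\{n:\ell_n(u(t))<-b\}\le\#\{n:\ell_n(u(0))<b\}\le k ,
\]
where $k\ge1$ is a constant. Thus $\ell_k(u(t))\ge-b$ for all $t$.

{\em Step 2: a barrier for $\ell_0$.} Let $T:=\ell_n(u(0))-1/2$, where $n$ is a large constant. Then $T=n+O(1)$ and $\ell_0(u(0))>-T$. By Lemma \ref{lem:spectrum}(i) and isospectrality,
\begin{equation}\label{eq:gap}
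{\rm dist}\big(T,{\rm spec}\,\LL^+_{u(t)}\big)\ge1/6\qquad\text{for all }t .
\end{equation}
Suppose that $\ell_0=-T$ at some point $u$ of the path. Put $y_p=\ell_p-\ell_0\ge p$. All factors of $\kappa_0$ are at most $1$, so Step 1 gives
\[
\kappa_0\le\prod_{p=1}^k\frac{y_{p-1}+1}{y_p}=\frac1{y_k}\prod_{p=1}^{k-1}\Big(1+\frac1{y_p}\Big)\le\frac k{T-b}.
\]
The form $q(f)=\1(L_u+T)f|f\2$ is nonnegative, has $f_0$ in its kernel, and satisfies $q(Sf)=q(f)+\|f\|^2$. Hence $q(Sf_0)=1$ and
\[
q(S^*f_0)\le q(SS^*f_0)=q\big(f_0-\1f_0|1\21\big)=\kappa_0\,\big(T+\tfrac12-c\big)\le C .
\]
So $g:=T_{a_+}f_0$ satisfies $\|g\|\le C$ and $q(g)\le C$.

Let $\chi$ be the spectral projector of $L_u$ for $(-\infty,0]$, and let $\phi$ be the solution of $(T-L_u)\phi=\chi g$ in the range of $\chi$. Then $\|\phi\|\le C/T$ and $\|g-\chi g\|^2\le q(g)/T$. Therefore
\[
(\LL^+_u-T)\begin{pmatrix}\phi\\f_0\end{pmatrix}=\begin{pmatrix}g-\chi g\\T_{\overline{a_+}}\phi\end{pmatrix}=O(T^{-1/2}).
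\]
Since $\LL_u^+$ is self-adjoint, this contradicts \eqref{eq:gap} if $n$ is large enough. Hence $\ell_0>-T$ along the path, and $\|\zeta\|^2=\frac12-c-\ell_0\le T+R_0+1$.
\end{proof}

Along an isospectral path in $\D_\delta$, each $\nu_n(\lambda)$, $|\lambda|=\rho$, moves continuously in a discrete set. So the $\Gamma_n$ are constant, and the two propositions give the following.

\begin{Coro}\label{coro:compact}
Let $u_0\in H^s_r$, $s\ge0$. The points that can be joined to $u_0$ by an isospectral path form a relatively compact subset of $H^s_r$.
\end{Coro}

\section{Birkhoff coordinates for the high modes}\label{sec:coordinates}
The goal of this section is to show that the $\Gamma_n$ generate a torus action, and to linearize it. The key fact is the following proposition, which is proved in Section \ref{sec:periodic}.

\begin{Prop}\label{prop:periodic}
Let $V_2\ne0$ and $n\ge N$. If $u(t)$, $0\le t\le2\pi$, is a smooth real solution of $\partial_tu=X_{J_n}(u)$ in $\D_\delta$, then $u(2\pi)=u(0)$.
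\end{Prop}

Let $\T^\infty:=\prod_{n>N}\T$, with the product topology and the Haar measure $d\theta$. It acts on $\D_\delta$ by the rotations $\Rot_\theta:(\zeta_n,\eta_n)\mapsto(e^{i\theta_n}\zeta_n,e^{-i\theta_n}\eta_n)$, $n>N$, which fix the other variables. Put $\varepsilon=\varepsilon(c):=(N-\re c)^{-1/2}$. All maps below preserve $c$ and depend holomorphically on it.

\begin{Prop}\label{prop:coordinates}
After increasing $t_*$ and decreasing $\delta$, the following holds whenever $N\ge0$ and $N-c_0\ge t_*$.
\begin{itemize}
\item[(i)] The Hamiltonian flows of the $\Gamma_n$, $n>N$, extend to a continuous action $\Phi^\theta$ of $\T^\infty$ on a neighborhood of $\D_\delta$, and $\Phi^\theta=\Rot_\theta+O(\varepsilon)$.
\item[(ii)] There is a biholomorphic map $\Xi={\rm Id}+O(\varepsilon)$ between neighborhoods of $\D_\delta$ which preserves real points and satisfies $\Xi\circ\Phi^\theta=\Rot_\theta\circ\Xi$. Write $\Xi(c,\zeta)=(c,y,\xi)$ at real points, with $y=(y_n)_{1\le n\le N}$ and $\xi=(\xi_n)_{n>N}$. Then
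\[
\Gamma_n=b_n(c)+|\xi_n|^2,\qquad n>N,
\]
where $b_n$ depends only on $c$.
\end{itemize}
\end{Prop}
\begin{proof}
We halve $\delta$ a fixed number of times without changing notation, and take $t_*$ so large that all errors $O(\varepsilon)$ are much smaller than $\delta$. By Cauchy's estimate and convexity, a holomorphic map ${\rm Id}+O(\varepsilon)$ on $\D_\delta$ sends $\D_{\delta/2}$ biholomorphically onto a set containing $\D_{\delta/4}$.

(i) For a real sequence $\theta$ with $|\theta_n|\le4\pi$, the function $\mathcal K_\theta=\sum_{n>N}\theta_n(\Gamma_n-\gamma_n)$ is $O(\varepsilon)$ by \eqref{eq:close}. By \eqref{eq:canonical} and Cauchy's estimate, so are its Hamiltonian vector field and the differential of that field. The function $\sum\theta_n\gamma_n$ generates the isometries $\Rot_{t\theta}$. By Duhamel's formula, the time-one map $\Phi^\theta$ of $\sum\theta_n\Gamma_n$ is therefore defined and holomorphic, and equals $\Rot_\theta+O(\varepsilon)$.

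If $\theta^j\to\theta$ componentwise, then $\mathcal K_{\theta^j}\to\mathcal K_\theta$ uniformly by \eqref{eq:close}, and $\Rot_{t\theta^j}\to\Rot_{t\theta}$ strongly. Gronwall's lemma shows that $\Phi^\theta(c,\zeta,\eta)$ is jointly continuous in all variables.

For the same reasons, the flow of $J_n$, $n\ge N$, exists for $|t|\le2\pi$ and is $O(\varepsilon)$-close to a rotation. By Proposition \ref{prop:involution}, its real trajectories in $H^0_r$ are isospectral. As $X_{J_n}$ is analytic on each $H^s_r$, Corollary \ref{coro:compact} shows that smooth data stay smooth. By Propositions \ref{prop:involution} and \ref{prop:periodic}, the flows of the $J_n$ commute and are $2\pi$-periodic at smooth real points. By density and analyticity, this holds on $\D_\delta$. If $V_2=0$, periodicity follows by letting $V_2\to0$ with $\rho$ fixed, since the flows depend continuously on $V$. Thus $\Phi^\theta$ is $2\pi$-periodic in each $\theta_n$, and $\Phi^\theta\Phi^{\theta'}=\Phi^{\theta+\theta'}$ for finitely supported sequences. Continuity gives (i).

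(ii) The map $\Xi_1:=\int_{\T^\infty}\Rot_{-\theta}\circ\Phi^\theta\,d\theta$ is holomorphic, preserves real points, equals ${\rm Id}+O(\varepsilon)$, and satisfies $\Xi_1\circ\Phi^\theta=\Rot_\theta\circ\Xi_1$. Hence
\[
G_n:=\Gamma_n\circ\Xi_1^{-1}-\zeta_n\eta_n
\]
is rotation invariant, and is $O(\varepsilon)$ uniformly in $n$.

The $n$th circle fixes the convex set $\{\zeta_n=\eta_n=0\}$. So the vector field of $\Gamma_n$, and with it the differential of $\Gamma_n$ at fixed $c$, vanishes on the preimage of this set under $\Xi_1$. Therefore $G_n$ equals a constant $b_n(c)$ on $\{\zeta_n=\eta_n=0\}$. On $\{\zeta_n=0\}$, the function $G_n$ is holomorphic and invariant under rotation of $\eta_n$, hence independent of $\eta_n$. The same holds with $\zeta_n$ and $\eta_n$ exchanged. It follows that
\[
G_n=b_n(c)+a_n\,\zeta_n\eta_n ,
\]
with $a_n$ holomorphic, rotation invariant, and real at real points. The maximum principle in $\zeta_n$ and $\eta_n$ gives $\sup_n|a_n|=O(\varepsilon)$ on a smaller domain. Let $\Xi_2$ multiply $\zeta_n$ and $\eta_n$ by $\sqrt{1+a_n}$ for each $n>N$. Then $\Xi:=\Xi_2\circ\Xi_1$ has the stated properties.
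\end{proof}

It remains to find integrals for the first $N$ modes. Let $Q$ be the Riesz projector of $\LL(\rho)$ for the $2N$ eigenvalues in the strip of Lemma \ref{lem:spectrum}(ii). The functions $\tr(\LL(\rho)^jQ)$, $1\le j\le2N$, are holomorphic on $\D_\delta$ and real at real points. They commute with each other and with the $\Gamma_n$. As functions of $(c,y,\xi)$, they therefore depend on $\xi$ only through the moduli $|\xi_n|$. We view $y$ as a point of $\R^{2N}$.

\begin{Lem}\label{lem:independent}
One can choose $N$ of these functions, $F=(F_1,\dots,F_N)$, so that some $N\times N$ minor of $\partial_yF$ does not vanish identically on $(-\infty,c_0)\times\mathbb B_R$.
\end{Lem}
\begin{proof}
Keep $N$ fixed and let $c\to-\infty$. Lemma \ref{lem:spectrum} then applies to all $n\ge0$. So the $2N$ eigenvalues are simple, and the differentials of their first $2N$ power sums span the same space as their own differentials. Moreover, $\nu_n-\ell_n\to0$ and $\Xi-{\rm Id}\to0$, uniformly on complex neighborhoods. Hence, for $0\le n<N$, the derivative $\partial_y\nu_n$ converges to $-\partial_y\sum_{n<k\le N}|y_k|^2$. These $N$ limits are independent wherever all $y_k\ne0$.
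\end{proof}

\section{Proof of Theorem \ref{th:main} and Theorem \ref{th:converse}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{th:main}(i)]
By Proposition \ref{prop:GKT}, equation \eqref{eq:fBO} reads
\[
\dot\zeta_n=i(n^2-2cn)\zeta_n+\mathcal N_n(\zeta),\qquad\mathcal N_n(\zeta)=-2i\zeta_n\sum_k\min(n,k)\gamma_k+d\zeta_n[V'] ,
\]
and $\mathcal N:\h^{s+1/2}\to\h^{s+1/2}$ is real analytic for every $s\ge0$. The linear part generates a unitary group, which is strongly continuous in $(t,c)$. The contraction principle gives a unique maximal solution in $H^s_r$. It depends continuously on the initial data, and is $C^1$ in the data for fixed $c$. It is global if its orbit is relatively compact.

For $s\ge2$, \eqref{eq:conserved} shows that the solution is an isospectral path. By Corollary \ref{coro:compact}, its orbit is relatively compact in $H^s_r$, so it is global. In particular, smooth data give global smooth solutions. For $0\le s<2$, approximation by smooth data shows that the solution is isospectral, and Corollary \ref{coro:compact} applies again.
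\end{proof}

\begin{Lem}\label{lem:commute}
Let $G$ be one of the functions $F_j$ or $\Gamma_n$, and let $\varphi^\sigma$ be its flow. Let $u$ be smooth, and assume that $\Sc^t\varphi^\sigma u$ is defined and lies in $\D_\delta$ for all $t,\sigma\in\R$. Then $\Sc^t\varphi^\sigma u=\varphi^\sigma\Sc^tu$.
\end{Lem}
\begin{proof}
Differentiating $\{H_V,G\}=0$ and using the symmetry of the Hessians, we get $dX_G[X_{H_V}]=dX_{H_V}[X_G]$ at smooth points. So for $v=\varphi^\sigma u$, the function $w(t)=X_G(\Sc^tv)$ solves the linearized equation $\partial_tw=\partial_x(|D|w-2w\,\Sc^tv)$. Smooth solutions of this equation are unique, by the $L^2$ energy estimate. Hence $d\Sc^t[X_G(v)]=X_G(\Sc^tv)$, which says that $\sigma\mapsto\Sc^t\varphi^\sigma u$ is a trajectory of $X_G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(ii)]
Let $\mathcal O^s$ be the interior of the union of all Kronecker tori in $H^s_r$. It is open and invariant, and the solutions in it are almost periodic. We have to show that its intersection with
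\[
\mathcal U:=\{u\in H^s_r:\ |c|<R_0,\ \|\zeta\|<R_0\}
\]
is dense in $\mathcal U$, for every $R_0\ge1$.

Take $R_1$ from Proposition \ref{prop:barrier}, and set $R=R_1+3$ and $c_0=R_0$. Choose $N$ so large that Proposition \ref{prop:coordinates} holds with $\|\Xi-{\rm Id}\|\le1$. Let $F$ be given by Lemma \ref{lem:independent}. Call $u\in\mathcal U$ {\em regular} if $\partial_yF(c,y,\xi(u))$ has rank $N$ at every $y$ with
\[
\|(y,\xi(u))\|\le R_1+2,\qquad F(c,y,\xi(u))=F(u).
\]
Since $y$ ranges over a bounded subset of $\R^{2N}$, a limit in $\mathcal U$ of nonregular points is nonregular. So the regular points form an open set. It suffices to show that they are dense in $\mathcal U$ and lie on Kronecker tori.

{\em Step 1: regular points are dense.} The minor of Lemma \ref{lem:independent} cannot vanish on a nonempty open subset of $\mathcal U$. Otherwise, by analyticity, it would vanish on the connected set $\mathcal U$. By density it would then vanish on an open subset of $\R\times\h^0$, and hence identically.

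Let $u\in\mathcal U$ be a point where the minor is nonzero. Then $F(c,\cdot,\xi(u))$ is open near $y(u)$. By Sard's theorem, there are points $y^j\to y(u)$ at which it takes regular values. The points $\Xi^{-1}(c,y^j,\xi(u))$ tend to $u$ in $\R\times\h^0$ and have the same $\Gamma_n$ as $u$. By Proposition \ref{prop:compact}, they belong to $H^s_r$ and tend to $u$ in $H^s_r$. For large $j$ they are regular.

{\em Step 2: the torus through a regular point $u$.} The trajectories of the $X_{F_j}$ are isospectral paths. By Proposition \ref{prop:barrier} and Corollary \ref{coro:compact}, any succession of these flows, started at $u$, is defined for all times and stays in $\|\zeta\|\le R_1$. The flows commute with each other and with $\Phi^\theta$. We thus obtain an orbit $\mathcal T$ of the abelian group $\mathbb G:=\R^N\times\T^\infty$.

The moduli $|\xi_n|$ are constant on $\mathcal T$. For these fixed moduli, the $X_{F_j}$ project to commuting vector fields in the variable $y$. These are tangent to the $N$-dimensional manifold
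\[
\mathcal Y:=\{y:\ \|(y,\xi(u))\|<R_1+2,\ F(c,y,\xi(u))=F(u)\}.
\]
We claim that they are independent at every point of $\mathcal Y$. Let $G=\sum\mu_jF_j$, and suppose that the $y$-component of $X_G$ vanishes at $(y,\xi(u))$. The field $X_G$ preserves $|\xi_n|$ and commutes with the rotations. So its $\xi_n$-component is $i\theta_n\xi_n$ for some $\theta_n\in\R$, also when $\xi_n=0$. At this point, $X_G$ is therefore the limit in $\h^0$ of the sums $\sum_{N<n\le m}\theta_nX_{\Gamma_n}$. By \eqref{eq:canonical}, $dG$ is the limit of $\sum_{N<n\le m}\theta_n\,d\Gamma_n$ at fixed $c$. Since $\partial_y\Gamma_n=0$, we get $\partial_yG=0$. As $u$ is regular, all $\mu_j$ vanish, which proves the claim.

The $\R^N$-orbit $\mathcal Y_0$ of $y(u)$ is thus open and closed in $\mathcal Y$. It is contained in $\|(y,\xi(u))\|\le R_1+1$, so it is compact, and hence a torus of dimension $N$. In the coordinates $(y,\xi)$,
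\[
\mathcal T=\mathcal Y_0\times\{\xi:\ |\xi_n|=|\xi_n(u)|\ \ \forall n>N\}.
\]
This is a compact subset of $\h^0$. By Proposition \ref{prop:compact}, it lies in $H^s_r$ and the two topologies agree on it. The $\sigma$-compact, locally compact group $\mathbb G$ acts continuously and transitively on $\mathcal T$. So $\mathcal T$ is homeomorphic to the compact abelian group $\mathbb G/\mathbb G_u$, where $\mathbb G_u$ is the stabilizer of $u$.

{\em Step 3: the motion on $\mathcal T$.} The solution $\Sc^tu$ stays in $\|\zeta\|\le R_1$ and preserves $F$ and all $|\xi_n|$. By continuity, its $y$-component stays in $\mathcal Y_0$. Hence $\Sc^tu=g_t\cdot u$ for a continuous curve $g_t$ in $\mathbb G/\mathbb G_u$.

If $g\in\mathbb G$ has finitely many nonzero components, Lemma \ref{lem:commute} gives $\Sc^t(g\cdot v)=g\cdot\Sc^tv$ for smooth $v\in\mathcal U$. By continuity, this extends first to $v=u$ and then to all $g\in\mathbb G$. So $\Sc^t$ acts on $\mathcal T$ as the translation by $g_t$, and $g_{t+t'}=g_tg_{t'}$. Thus $\mathcal T$ is a Kronecker torus.
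\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}(iii)]
Take $R=M+3$, $N=0$, and $c_0=-c_M$, with $c_M\ge t_*$ so large that $\|\Xi-{\rm Id}\|\le1$. If $c<-c_M$ and $\|u-c\|_{L^2}<M$, then $\|\zeta\|<M$. The solution preserves all $|\xi_n|$, $n\ge1$, as long as it stays in $\mathbb B_R$. It therefore remains on the $\T^\infty$-orbit of $u$, which lies in $\mathbb B_{M+2}$. Step 3 above, with $\mathbb G=\T^\infty$, shows that this orbit is a Kronecker torus. Since these $u$ form an open set, they belong to $\mathcal O^s$.
\end{proof}

\begin{Rem}
In the regime of Theorem \ref{th:main}(iii), the map $u\mapsto\xi$ is a nonlinear Fourier transform for \eqref{eq:fBO}. Its components are real analytic, and each of them rotates with constant angular velocity.
\end{Rem}

\begin{proof}[Proof of Theorem \ref{th:converse}]
The assumption says that $d\mathcal F_f[V']+d\mathcal G[X_{H_0}]=0$ at smooth points. Since $d\ell_n[V']=-\1T_{V'}f_n|f_n\2$, this reads
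\begin{equation}\label{eq:homological}
d\mathcal G[X_{H_0}]=2\re\sum_{j\ge1}ij\widehat V(j)\sum_{n\ge0}f'(\ell_n)\,(Z^j)_{nn}.
\end{equation}
We restrict this identity to a two-gap torus
\[
c=0,\qquad\zeta_1=\sqrt{\gamma_1}\,e^{i\theta_0},\qquad\zeta_2=\sqrt{\gamma_2}\,e^{i(\theta_0+\theta_1)},\qquad\zeta_n=0\quad(n\ge3),
\]
with $\gamma_1,\gamma_2>0$. By \eqref{eq:omega}, $X_{H_0}=2\ell_0\partial_{\theta_0}+2\ell_1\partial_{\theta_1}$ on this torus. For any $x$ with $\frac1k<x<\frac3{2(k-1)}$, we can choose $\gamma_1,\gamma_2$ so that $\ell_0=-x$ and $\ell_1=(k-1)x$. Then the coefficient of $e^{-i((k-1)\theta_0+\theta_1)}$ on the left side of \eqref{eq:homological} vanishes.

By \eqref{eq:Z}, $Ze_n=e_{n+1}$ for $n\ge2$. So $(Z^j)_{nn}=0$ for $n\ge2$, and for $n\in\{0,1\}$, $(Z^j)_{nn}$ is a sum over closed paths of length $j$ in $\{0,1\}$. Again by \eqref{eq:Z}, the quantities $Z_{00}$, $Z_{11}$, and $Z_{01}Z_{10}$ are nonzero constant multiples of $e^{-i\theta_0}$, $e^{-i\theta_1}$, and $e^{-i(\theta_0+\theta_1)}$. A closed path with $j_0$ visits to $0$ and $j_1$ visits to $1$ thus contributes a multiple of $e^{-i(j_0\theta_0+j_1\theta_1)}$. The harmonic under consideration comes only from paths of length $k$ that visit $1$ exactly once. Their total contribution is
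\[
ik\widehat V(k)\,\big((k-1)f'(\ell_0)+f'(\ell_1)\big)\,Z_{00}^{k-2}Z_{01}Z_{10}.
\]
Hence $f'((k-1)x)=-(k-1)f'(-x)$ on an interval, and by analyticity on $\R$. Since $k-1\ge2$, a comparison of Taylor coefficients shows that $f'$ is a multiple of $x$.
\end{proof}

\section{Periodicity of the action flows}\label{sec:periodic}
In this section we prove Proposition \ref{prop:periodic}, using the notation of Section \ref{sec:Poisson}. The circle $|\lambda|=\rho$ corresponds to $|w|=\varrho$, where $\varrho:=r\sqrt\rho<1$. So $J_n$ is the mean of $\nu_n(w^2/r^2)$ over $|w|=\varrho$.

Let $P_t(w)$ be the Riesz projector of $\A_{u(t)}(w)$ for the eigenvalue $\nu_n$. It is holomorphic in an annulus around $|w|=\varrho$, and $P_t(-w)=\sigma_3P_t(w)\sigma_3$ by \eqref{eq:symA}. Let $M_{t,w}(z)$ and $\Theta_{t,w}$ be given by \eqref{eq:M} with $P=P_t(w)$, and put
\[
\mathcal M_t(z):=\frac1{4i}\cdot\frac1{2\pi i}\oint_{|w|=\varrho}\big(\Theta_{t,w}+M_{t,w}(z)\big)\frac{dw}w .
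\]
This defines a holomorphic function $\mathcal M_t^{\rm in}$ on $|z|<\varrho$ and a holomorphic function $\mathcal M_t^{\rm mid}$ on $\varrho<|z|<1/\varrho$. Their values are bounded operators on $H_+^2$ and on $(H^1_+)^2$, where $H_+^2$ stands for $H_+\oplus H_+$, and they are continuous in $t$. By Lemma \ref{lem:rmatrix},
\begin{equation}\label{eq:LaxJ}
\partial_t\A_{u(t)}(z)=\big[\mathcal M^{\rm mid}_t(z),\A_{u(t)}(z)\big].
\end{equation}

By moving the contour, both functions extend across $|z|=\varrho$. Their difference is given by the residues of $M_{t,w}(z)/w$ at $w=z$ and $w=-z$. Each of these residues equals $2P_t(z)$. So in an annulus around $|z|=\varrho$,
\begin{equation}\label{eq:jump}
\mathcal M^{\rm in}_t(z)=\mathcal M_t^{\rm mid}(z)-iP_t(z).
\end{equation}

Let $g_t^{\rm in}(z)$ and $g_t^{\rm mid}(z)$ solve $\partial_tg_t=\mathcal M_tg_t$, $g_0={\rm Id}$, with the respective generators. They are holomorphic in $z$ and invertible. By \eqref{eq:LaxJ},
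\begin{equation}\label{eq:conj}
\A_{u(t)}(z)\,g_t^{\rm mid}(z)=g_t^{\rm mid}(z)\,\A_{u(0)}(z),
\end{equation}
and hence $P_t\,g_t^{\rm mid}=g_t^{\rm mid}P_0$. In view of \eqref{eq:jump}, the function $g_t^{\rm mid}e^{-itP_0}$ solves the same linear equation as $g_t^{\rm in}$. Thus
\[
g_t^{\rm in}(z)=g_t^{\rm mid}(z)\,e^{-itP_0(z)}
\]
near $|z|=\varrho$. Since $P_0(z)$ is a projector, $e^{-2\pi iP_0(z)}={\rm Id}$. Therefore $g:=g_{2\pi}^{\rm mid}$ extends holomorphically to $|z|<1/\varrho$.

By \eqref{eq:symM}, $g(-z)=\sigma_3g(z)\sigma_3$ and $g(1/z)=\sigma_2g(z)\sigma_2$. The second identity extends $g$ to the Riemann sphere, so $g$ is constant. It commutes with $\sigma_2$ and $\sigma_3$, so $g=\diag(G,G)$ for an invertible operator $G$ on $H_+$.

We now compare the blocks of \eqref{eq:conj} at $t=2\pi$. The off-diagonal blocks show that $G$ commutes with $S$ and $S^*$. Hence $G$ preserves $\ker S^*=\C1$, and it is a scalar because the vectors $S^n1$ span $H_+$. The diagonal blocks then give $L_{u(2\pi)}=L_{u(0)}$, that is, $u(2\pi)=u(0)$.\hfill$\square$

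\begin{thebibliography}{99}
\bibitem{AGK} A.~G. Abanov, A. Gromov, M. Kulkarni, {\em Soliton solutions of Calogero model in harmonic potential}, J. Phys. A 44 (2011), arXiv:1103.6231.
\bibitem{BG} D. Bambusi, P. G\'erard, {\em A Nekhoroshev theorem for some perturbations of the Benjamin-Ono equation with initial data close to finite gap tori}, arXiv:2312.02833.
\bibitem{BeG} J. Bernier, B. Gr\'ebert, {\em Long time dynamics for generalized Korteweg-de Vries and Benjamin-Ono equations}, Arch. Ration. Mech. Anal. 241 (2021), arXiv:2006.04397.
\bibitem{BCR} M. Bertola, M. Cafasso, V. Roubtsov, {\em Noncommutative Painlev\'e equations and systems of Calogero type}, Comm. Math. Phys. 363 (2018), arXiv:1710.00736.
\bibitem{FP} M.~V. Flamarion, E. Pelinovsky, {\em Interaction of interfacial waves with an external force: the Benjamin-Ono equation framework}, Symmetry 15 (2023), 1478.
\bibitem{FM} H. Flaschka, D.~W. McLaughlin, {\em Canonically conjugate variables for the Korteweg-de Vries equation and the Toda lattice with periodic boundary conditions}, Progr. Theoret. Phys. 55 (1976).
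\bibitem{G} P. G\'erard, {\em An explicit formula for the Benjamin-Ono equation}, Tunis. J. Math. 5 (2023).
\bibitem{GK} P. G\'erard, T. Kappeler, {\em On the integrability of the Benjamin-Ono equation on the torus}, Comm. Pure Appl. Math. 74 (2021), arXiv:1905.01849.
\bibitem{GKT1} P. G\'erard, T. Kappeler, P. Topalov, {\em Sharp well-posedness results of the Benjamin-Ono equation in $H^s(\T,\R)$ and qualitative properties of its solutions}, Acta Math. 231 (2023).
\bibitem{GKT2} P. G\'erard, T. Kappeler, P. Topalov, {\em On the analyticity of the nonlinear Fourier transform of the Benjamin-Ono equation on $\T$}, arXiv:2109.08988.
\bibitem{H} G. Huang, {\em Infinite-dimensional invariant tori for generalized Benjamin-Ono equations on the circle}, arXiv:2612.03140.
\bibitem{I} V.~I. Inozemtsev, {\em New completely integrable multiparticle dynamical systems}, Phys. Scripta 29 (1984), 518--520.
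\bibitem{KuP} S. Kuksin, G. Perelman, {\em Vey theorem in infinite dimensions and its application to KdV}, Discrete Contin. Dyn. Syst. 27 (2010).
\bibitem{KP} M. Kulkarni, A.~P. Polychronakos, {\em Emergence of Calogero family of models in external potentials: duality, solitons and hydrodynamics}, arXiv:1706.03809.
\bibitem{LY} J. Liu, X. Yuan, {\em A KAM theorem for Hamiltonian partial differential equations with unbounded perturbations}, Comm. Math. Phys. 307 (2011).
\bibitem{Ma} Y. Matsuno, {\em Interaction of an algebraic soliton with uneven bottom topography in a two-layer fluid system}, RIMS K\^oky\^uroku 922 (1995).
\bibitem{MZ} L. Mi, K. Zhang, {\em Invariant tori for Benjamin-Ono equation with unbounded quasi-periodically forced perturbation}, Discrete Contin. Dyn. Syst. 34 (2014).
\bibitem{Mi} A.~V. Mikhailov, {\em The reduction problem and the inverse scattering method}, Physica D 3 (1981).
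\bibitem{P} A.~P. Polychronakos, {\em New integrable systems from unitary matrix models}, Phys. Lett. B 277 (1992), 102--108, arXiv:hep-th/9110064.
\bibitem{RS} A.~G. Reyman, M.~A. Semenov-Tian-Shansky, {\em Reduction of Hamiltonian systems, affine Lie algebras and Lax equations}, Invent. Math. 54 (1979).
\bibitem{Z} J.-C. Zhao, {\em The Benjamin-Ono equation with 2D control input: approximate controllability and its application}, arXiv:2604.24130.
\end{thebibliography}

\end{document}
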